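\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\PGW}{\mathsf{PGW}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\proofof}[1]{\medbreak\noindent{\bf Proof of #1.} }

\title{Unattained optima and the local statistics of\\ factor of IID processes on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

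\begin{document}
\maketitle

\begin{abstract}
We prove that the supremum of the densities of factor of IID independent sets on the $d$-regular tree is not attained, for any $d\ge 3$. The same holds for maximum cuts, for minimum and maximum bisections, and for the measurable independence number of the Bernoulli shift of a free group.

We also describe the local statistics of factors. A fully supported law on a ball of the tree is the marginal of a factor of IID if and only if it is the marginal of a block factor, and if and only if it is an interior point of the set of marginals of weak limits of factors.

On the Poisson Galton--Watson tree of mean $\lambda$ there is a phase transition: a factor of IID independent set of optimal density exists if and only if $\lambda\le e$. Thus the independence ratio of $G(n,\lambda/n)$ is achieved by a single factor exactly when Karp--Sipser leaf removal achieves it.
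\end{abstract}

\section{Introduction and results}

Consider the $d$-regular tree $\T_d$, $d\ge 3$, with vertex set $V$ and root $o$, and a group $\Gamma\le\Aut(\T_d)$ that is transitive on $V$. The main examples are $\Aut(\T_d)$ and a free group acting on its standard Cayley graph. Let $A$ be a finite set, and let $U=(U_v)_{v\in V}$ be independent uniform labels from $[0,1]$. A {\bf factor of IID (FIID)} is a process $X=\phi(U)$, where $\phi:[0,1]^V\to A^V$ is measurable and $\Gamma$-equivariant. It is a {\bf block factor} of radius $R$ if $X_v$ depends only on the labels in the ball $B_R(v)$. Block factors model randomized local algorithms, and every FIID is approximated by them: if $X^R_v$ is the most likely value of $X_v$ given $U|_{B_R(v)}$, with ties broken by a fixed order on $A$, then
$$\eta_R(X):=\P(X^R_o\ne X_o)\to 0\qquad\text{as }R\to\infty.$$

Let $\alpha^*(\Gamma)$ be the supremum of the {\bf densities} $\P(o\in I)$ of FIID independent sets $I$. For $\Aut(\T_d)$, it is a lower bound for the independence ratio of large girth $d$-regular graphs, so it is less than $1/2$ by Bollob\'as \cite{Bol}. There is a long sequence of constructions of increasing density; see \cite{CGHV,HW,Cs}. A conjecture of Szegedy, recorded in \cite{LN}, predicted that FIID independent sets have the same possible densities as independent sets in random regular graphs. It was refuted for large $d$ by Gamarnik and Sudan \cite{GS}, and Rahman and Vir\'ag \cite{RV} found the asymptotics of $\alpha^*$ as $d\to\infty$. For a free group $\Gamma$, the number $\alpha^*(\Gamma)$ is the {\bf measurable independence number} of the Bernoulli shift, studied by Conley and Kechris \cite{CK}.

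Is there a best FIID independent set? By compactness, the density $\alpha^*$ is attained by a weak limit of FIIDs. Correspondingly, Conley, Kechris and Tucker-Drob \cite{CKT} showed that the measurable independence number is attained in some weakly equivalent action. For the Bernoulli shift itself, as far as we know, the question has been open in every degree.

The closest earlier results are spectral. The neighbour correlation of a real-valued FIID is at most $2\sqrt{d-1}/d$ \cite{BSV}, and this value is not attained, because spectral measures of FIIDs are absolutely continuous \cite{BV}. Harangi and Vir\'ag \cite{HV} and Lyons \cite{Ly} showed that the class of FIIDs is not weakly closed, and \cite{Ly} contains a $\{0,1\}$-valued example. These arguments use explicit knowledge of the extremal value or of the process, which is not available for independent sets or cuts. A particular construction can often be improved by local changes to its output, as in \cite{Ly}. That cannot work in general, since an optimal weak limit is not improved by any equivariant operation, even one that uses fresh labels; see \cite{Ind}.

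Our first result answers the question. A {\bf cut} is a $\{0,1\}$-valued process $X$, and its {\bf size} is $\E\,|\{v\sim o: X_v\ne X_o\}|$. It is a {\bf bisection} if $\P(X_o=1)=1/2$.

\begin{theorem}[No optimal factors]\label{t.noopt}
Let $d\ge3$, and let $\Gamma\le\Aut(\T_d)$ be transitive.

{\bf (a)} Every FIID independent set has density $\alpha<\alpha^*(\Gamma)$. If it is a block factor of radius $R$, then, with a constant $c(d)>0$,
$$\alpha^*(\Gamma)\ge\alpha+c(d)\,(1-2\alpha)^2\,(d-1)^{-2R}.$$

{\bf (b)} There is no largest FIID cut, and there is no largest or smallest FIID bisection.
\end{theorem}

The idea is to change the input of the factor instead of its output. Remove a sparse random set of vertices. Each removed vertex joins the independent set with probability $1-\alpha$. If it joins, it asks all its neighbours to be out, and otherwise it asks them all to be in. Each remaining component then runs the original factor on its own copy of the labels, conditioned locally so as to satisfy most of these requests. Since we are on a tree, the requests received by one component come from different vertices. They are therefore independent, and each has the law of the original output, so the conditioned labels are again exactly IID. The remaining vertices keep density $\alpha$, while the removed ones have density $1-\alpha>\alpha$.

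To state the general version, fix $r\ge1$, and call the law $\pi^X$ of $X|_{B_r(o)}$ the {\bf marginal} of $X$. Let $\cB\subseteq\cF\subseteq\cP$ be the sets of marginals of block factors, of FIIDs, and of all $\Gamma$-invariant processes. We equip them with the $\ell^1$-norm. The common closure $\overline\cB=\overline\cF$ consists of the marginals of weak limits of FIIDs. For an edge $e=uv$, let $W_e:=B_r(u)\cap B_r(v)$, and let $\pi^X_e$ be the law of $X|_{W_e}$. For $r=1$, the window $W_e$ is just $\{u,v\}$.

\begin{theorem}[Factors can be moved towards invariant processes]\label{t.move}
Let $X$ be a FIID and $Y$ any $\Gamma$-invariant process such that $\pi^Y_e\le\kappa\,\pi^X_e$ for all edges $e$, with some $\kappa<\infty$. Then, for all $R\ge0$ and $0<t\le 1/(4d\kappa)$, there is a FIID $Z$ with
\begin{equation}\label{e.move}
\big\|\pi^Z-(1-t)\pi^X-t\,\pi^Y\big\|\le C(d,r)\Big(\kappa\,\eta_R(X)\,t+\kappa^2(d-1)^{2R}\,t^2\Big).
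\end{equation}
In particular, the distance of $(1-t)\pi^X+t\,\pi^Y$ from $\cF$ is $o(t)$ as $t\to0$.
\end{theorem}

So a FIID that maximizes the expectation of a local function among FIIDs must be at least as good as every invariant process that uses only the same window patterns. Theorem~\ref{t.move} also determines which fully supported points of $\overline\cF$ belong to $\cF$.

\begin{theorem}[The local statistics of factors]\label{t.equiv}
For any $\pi\in\cP$ with full support in $A^{B_r(o)}$, the following are equivalent:
\begin{itemize}
\item[{\rm (F)}] $\pi$ is the marginal of a FIID.
\item[{\rm (B)}] $\pi$ is the marginal of a block factor.
\item[{\rm (I)}] $\pi$ is an interior point of $\overline\cF$, relative to the affine hull of $\cP$.
\end{itemize}
\end{theorem}

Full support cannot be dropped: perfect matchings of $\T_d$ can be obtained as FIIDs \cite{LN}, and their marginals lie on the boundary of $\cP$.
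\medskip

On a random tree, the tree itself may dictate the solution, and then optimal factors can exist. Let $(T,o)$ be the Galton--Watson tree $\PGW(\lambda)$ with Poisson offspring of mean $\lambda$, the local limit of $G(n,\lambda/n)$. Here a FIID is a process $X_v=\phi(T,v,U)$, where $\phi$ is a measurable isomorphism-invariant function of a rooted labelled tree. Densities are averaged over the tree as well. For $\lambda\le e$, the leaf removal algorithm of Karp and Sipser \cite{KS} gives an optimal FIID independent set. For large $\lambda$, factors do not even approach the independence ratio of $G(n,\lambda/n)$ \cite{GS,RV}. We show that exact optimality is lost as soon as leaf removal fails.

\begin{theorem}[Optimal factors exist exactly up to $e$]\label{t.PGW}
The supremum of the densities of FIID independent sets on $\PGW(\lambda)$ is attained if and only if $\lambda\le e$.
\end{theorem}

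The proof goes through the {\bf cavity equation}
\begin{equation}\label{e.cavity}
g(T)=\Big(1-\sum_{u\sim o}g(T_{u\to o})\Big)^+\qquad\text{almost surely},
\end{equation}
where $T_{u\to v}$ is the component of $u$ after deleting the edge $uv$, rooted at $u$. Its distributional version was used in \cite{GNS}. A measurable $[0,1]$-valued function $g$ of rooted trees that satisfies~\eqref{e.cavity} is an {\bf endogenous solution}, in the terminology of Aldous and Bandyopadhyay \cite{AB}. One usually starts from such a solution and builds an optimizer. We go in the opposite direction.

\begin{proposition}[Optimality implies endogeny]\label{p.endo}
If some FIID independent set on $\PGW(\lambda)$ has the largest density among FIIDs, then~\eqref{e.cavity} has an endogenous solution.
\end{proposition}

\begin{proposition}[No endogeny above $e$]\label{p.noendo}
For $\lambda>e$, equation~\eqref{e.cavity} has no endogenous solution.
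\end{proposition}

The instability of the $\{0,1\}$-valued distributional solution above $e$ is well known \cite{KS,WH}. Proposition~\ref{p.noendo} also has to exclude all the solutions with fractional values.

Two questions are left open by our method.

\begin{question}
Is the gap between $\alpha^*$ and the best density of block factors of radius $R$ bounded below by a negative power of $R$?
\end{question}

\begin{question}
Does Theorem~\ref{t.equiv} hold on one-ended Cayley graphs, such as those of hyperbolic surface groups?
\end{question}

Finally, here are the consequences for finite graphs. The limit in part~(b) exists by \cite{BGT}.

\begin{corollary}[Optimal solutions on finite graphs]\label{c.finite}
{\bf (a)} Let $G_n$ be finite $d$-regular graphs converging locally to $\T_d$. No subsequential local limit of maximum independent sets, maximum cuts, or minimum or maximum bisections of $G_n$ is an $\Aut(\T_d)$-FIID.

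{\bf (b)} The limiting independence ratio of $G(n,\lambda/n)$ is the density of a FIID independent set on $\PGW(\lambda)$ if and only if $\lambda\le e$.
\end{corollary}

These statements are about a single factor. They do not decide whether a sequence of factors can approach the optimum on random graphs of small degree.

Section~\ref{s.cor} derives Theorems~\ref{t.noopt}, \ref{t.equiv}, \ref{t.PGW} and Corollary~\ref{c.finite} from the other results. Section~\ref{s.cond} contains the two conditioning arguments, which prove Theorem~\ref{t.move} and Proposition~\ref{p.endo}. Section~\ref{s.rep} proves Proposition~\ref{p.noendo}.

\section{Proofs of non-attainment and of the equivalences}\label{s.cor}

A uniform label encodes countably many independent ones, and labels break the symmetries of any finite neighbourhood. Hence a FIID construction may make independent random choices of local objects at vertices and at directed edges, provided that their laws are specified equivariantly. We use this without further comment.

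\proofof{Theorem~\ref{t.noopt}} We take $A=\{0,1\}$ and $r=1$. By approximation with block factors, the covariance of $X_u$ and $X_v$ in a FIID tends to $0$ as $\dist(u,v)\to\infty$. Consequently,
\begin{equation}\label{e.mixed}
\text{if }0<\P(X_o=1)<1,\text{ then }0<\P(X_o\ne X_v)<1\text{ for some }v\sim o.
\end{equation}
Otherwise, by transitivity, $X_u+X_v$ mod $2$ would be deterministic for all $u,v$, and the covariances would not decay.

{\bf (a)} The local maxima of the labels form an independent set of density $1/(d+1)$. This gives both claims when $\alpha\le1/(2d+2)$, so assume that $\alpha$ is larger. Let $X$ be the indicator of our independent set. On each edge, the patterns $01$ and $10$ have probability $\alpha$ each, and $\alpha<1/2$ by~\eqref{e.mixed}.

Let $Y$ be the indicator of a uniformly chosen class of the bipartition of $\T_d$. Theorem~\ref{t.move} applies with $\kappa=d+1$. For the resulting $Z$, the vertices with value $1$ whose neighbours all have value $0$ form a FIID independent set. By~\eqref{e.move}, its density is at least
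$$\alpha+t\,(1/2-\alpha)-C'(d)\big(\eta_R(X)\,t+(d-1)^{2R}t^2\big).$$
This exceeds $\alpha$ if we first take $R$ large and then $t$ small. For a block factor of radius $R$ we have $\eta_R(X)=0$, and we take $t=c'(d)(1-2\alpha)(d-1)^{-2R}$ with a small $c'(d)>0$.

{\bf (b)} For a $\Gamma$-invariant set of edges $F$, let $Y^F$ be chosen uniformly from the two configurations that cut exactly the edges of $F$. This is an invariant bisection.

Suppose that $X$ is a largest FIID cut, or a largest FIID bisection. Then $0<\P(X_o=1)<1$. Let $F$ be the set of edges that are cut with positive probability. On an edge of $F$, the patterns $01$ and $10$ have the same positive probability. On any other edge, both $00$ and $11$ have positive probability. There are finitely many edge orbits, so Theorem~\ref{t.move} applies to $Y^F$. By~\eqref{e.mixed}, $Y^F$ is strictly larger than $X$. We get FIID cuts $Z$ whose size exceeds that of $X$ by $ct-o(t)$, with $c>0$. If $X$ is a bisection, then $\P(Z_o=1)=1/2+o(t)$. Flipping each vertex of the more likely value independently with probability $o(t)$ then makes $Z$ a bisection, and changes its size by $o(t)$. In both cases we have a contradiction.

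For a smallest bisection, let $F$ be the set of edges that are cut almost surely. On the other edges, $00$ and $11$ have the same positive probability, because $X$ is a bisection. By~\eqref{e.mixed}, $Y^F$ is strictly smaller than $X$, and we conclude in the same way. \qed

\proofof{Theorem~\ref{t.equiv}} Call a signed measure $\Theta$ on $A^{B_r(o)}$ \emph{consistent} if it is invariant under the stabilizer of $o$, and its translates $\Theta_u,\Theta_v$ have the same marginal on $W_{uv}$ for every edge $uv$. Let $\cD$ be the linear space of consistent signed measures of total mass zero.

The set $\cP$ consists exactly of the consistent probability measures, by the usual Markov extension (compare \cite{Bow}). Indeed, given such a measure $\pi$, sample a pattern on $B_r(o)$ from it. Proceed outwards, sampling the pattern on $B_r(v)$ from $\pi_v$ conditioned to agree on $W_{uv}$ with the pattern of the parent $u$. The probability of a compatible family of patterns along a finite subtree is the product of the vertex probabilities divided by the product of the window probabilities. This does not depend on the root, so the process is invariant. Since $\cP$ contains the uniform measure, its affine hull is a translate of $\cD$.

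Both (F) and (I) imply that
\begin{equation}\label{e.tangent}
\dist(\pi+t\Theta,\cB)=o(t)\quad\text{as }t\downarrow0,\qquad\text{for every }\Theta\in\cD.
\end{equation}
For (I), this holds because $\overline\cB=\overline\cF$. For (F), full support gives $\pi+s\Theta\in\cP$ for some $s>0$, and we apply Theorem~\ref{t.move} to a process $Y$ with this marginal. We will deduce from~\eqref{e.tangent} that $\cB$ contains a neighbourhood of $\pi$ in $\pi+\cD$. This gives (B) and (I), and (B) trivially implies (F).

Let $\Theta\in\cD$. If a nonempty set $S$ is contained in some ball of radius $r$, then $\{v:S\subseteq B_r(v)\}$ is a finite subtree, whose size we denote by $n(S)$. By consistency, the marginal of $\Theta_v$ on $S$ is the same for all $v$ in this subtree. Let $q_S$ be its density with respect to the uniform measure, let $q_\emptyset=0$, and consider the Hoeffding components
$$h_S:=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}q_{S'}.$$
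Each $h_S$ has mean zero in each of its coordinates, and $\sum_{S\subseteq B_r(v)}h_S$ is the density of $\Theta_v$. There is a $c>0$ such that, whenever $\|\Theta\|\le c$, the function
$$1+\sum_{\emptyset\ne S\subseteq B_r(z)}\frac{h_S}{n(S)}$$
is the density of a probability measure $\nu_z$ on $A^{B_{3r}(z)}$.

For $t\le1/|B_{8r}(o)|$, there is a block factor set $Q\subset V$ of density $t$ whose points are more than $8r$ apart: thin the set of vertices whose label is the largest in their $8r$-ball. Take an invariant process $X'$ with marginal $\pi'$, independent of $Q$. For each $z\in Q$, overwrite $X'$ on $B_{3r}(z)$ by an independent sample from $\nu_z$. If $X'$ is a block factor, then so is the result. We claim that the marginal of the result is exactly
\begin{equation}\label{e.exact}
\pi'+tN\pi'+t\,\Theta,\qquad\text{where }N\pi':=\sum_{z\in B_{4r}(o)}(N_z\pi'-\pi'),
\end{equation}
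and $N_z$ is the linear operator that replaces the coordinates in $B_{3r}(z)$ by independent uniform ones.

To see this, note that $Q$ has at most one point in $B_{4r}(o)$, and points farther away have no effect on $B_r(o)$. The constant term of the density of $\nu_z$ accounts for $tN\pi'$. A term with $S\not\subseteq B_r(o)$ integrates to zero. If $S\subseteq B_r(o)\cap B_r(z)$, then $B_r(o)\subseteq B_{3r}(z)$, so the term contributes the density $t\,h_S/n(S)$. Each $S\subseteq B_r(o)$ occurs for exactly $n(S)$ vertices $z$, which proves~\eqref{e.exact}.

Taking $\pi'=\pi$ and $\Theta=0$ shows that $N\pi\in\cD$. By~\eqref{e.tangent}, we can choose $\pi'\in\cB$ with $\pi'=\pi-tN\pi+o(t)$. Then $\pi'+tN\pi'$ is a point of $\pi+\cD$ at distance $o(t)$ from $\pi$. By~\eqref{e.exact}, the ball of radius $ct$ around this point in $\pi+\cD$ lies in $\cB$. For small $t$, this ball is a neighbourhood of $\pi$. \qed

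\proofof{Theorem~\ref{t.PGW}} For $\lambda>e$, combine Propositions~\ref{p.endo} and~\ref{p.noendo}.

For $\lambda\le e$, run leaf removal in rounds. In each round, put the vertices of current degree at most $1$ into $I$, except that from an isolated edge we take only the endpoint with the smaller label. Then delete these vertices and their neighbours. For $\lambda\le e$, every vertex is almost surely deleted after finitely many rounds. This is the theorem of Karp and Sipser \cite{KS}; see \cite{BLS} for the formulation on the tree.

The set $I$ is a FIID independent set. Pair each vertex outside $I$ with one of the leaves that caused its deletion. This splits the vertices into edges and singletons, each containing exactly one vertex of $I$. Any other FIID independent set has at most one vertex in each part. By the mass transport principle \cite{AL}, its density is at most that of $I$. \qed

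\proofof{Corollary~\ref{c.finite}} A FIID solution on the limiting tree can be approximated by a block factor and run on the finite graphs. After deleting conflicts or rebalancing, we get solutions whose normalized values are arbitrarily close to that of the FIID; see \cite[Section 4]{Ly}. So a FIID that achieves the limiting optimal value is optimal among FIIDs. Theorems~\ref{t.noopt} and~\ref{t.PGW} now give (a) and the case $\lambda>e$ of (b).

For $\lambda\le e$, a bounded number of rounds of leaf removal deletes all but an arbitrarily small fraction of $G(n,\lambda/n)$. The pairing above then shows that the density of $I$ is the limiting independence ratio. \qed

\section{Using sparse conditioning}\label{s.cond}

In the general construction, the single removed vertices are replaced by a Poisson process of finite labelled subtrees, that is, by a Poisson zoo \cite{PR}. These subtrees will be biased towards $Y$, while their boundary edges will look like those of $X$.

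\proofof{Theorem~\ref{t.move}} Write $X=\phi(U)$, $\eta=\eta_R(X)$, $\ell=R+r$, and $b_k=|B_k(o)|$. Note that $\kappa\ge1$. Put $\theta=1/(2d\kappa)$, and define $\eps$ by $t=\theta(1-e^{-\eps})$. Since $t\le\theta/2$, we have $\eps\le2t/\theta=4d\kappa t$.

\smallskip\noindent\emph{The patches.} Let $\tilde Y$ be a sample of $Y$ with probability $\theta$, and a sample of $X$ otherwise. Given $\tilde Y$, open the edges independently, an edge $e$ with $\tilde Y|_{W_e}=a$ being open with probability
$$\frac{\theta\,\pi^Y_e(a)}{\theta\,\pi^Y_e(a)+(1-\theta)\,\pi^X_e(a)}\le\frac{\theta\kappa}{1-\theta}\le\frac1d.$$
All open clusters are then finite, and $\P(e\text{ is closed},\ \tilde Y|_{W_e}=a)=(1-\theta)\pi^X_e(a)$.

A \emph{patch} is a pair $(D,\xi)$, where $D$ is a finite subtree and $\xi$ is an $A$-valued pattern on its $r$-neighbourhood. Let $w(D,\xi)$ be the probability that $D$ is an open cluster and $\tilde Y$ extends $\xi$. For every vertex $v$ and every neighbour $u$ of $v$,
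\begin{align}
w\big\{(D,\xi):v\in D,\ \xi|_{B_r(v)}=b\big\}&=\P\big(\tilde Y|_{B_r(v)}=b\big),\label{e.vertex}\\
w\big\{(D,\xi):v\in D,\ u\notin D,\ \xi|_{W_{uv}}=a\big\}&=(1-\theta)\,\pi^X_{uv}(a).\label{e.edge}
\end{align}
Let $\Pi$ be a Poisson process of patches with intensity $\eps w$, independent of $U$. It is a FIID, since we can let each vertex of $D$ produce copies of $(D,\xi)$ at rate $\eps w(D,\xi)/|D|$. A patch \emph{covers} the vertices of $D$. By~\eqref{e.vertex}, the number of patches covering a given vertex is Poisson with mean $\eps$.

We will give each vertex $v$ a pattern $\sigma_v\in A^{B_r(v)}$. A covered vertex $v$ chooses one of the patches covering it uniformly at random, and sets $\sigma_v=\xi|_{B_r(v)}$.

\smallskip\noindent\emph{The requests.} Let $C$ be a component of the uncovered vertices. A \emph{boundary edge} of $C$ is a directed edge $(u,v)$ with $u\in C$ and $v\notin C$. Its \emph{request} is $a_{uv}:=\sigma_v|_{W_{uv}}$. We claim that, given that $o$ is uncovered and given its component $C_o$, the requests on the boundary edges of $C_o$ are independent, with laws $\pi^X_{uv}$.

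Indeed, let $\Pi_v$ consist of those patches of $\Pi$ whose vertex closest to $o$ is $v$. These Poisson processes are independent. A vertex is in $C_o$ if and only if $\Pi_v$ is empty for every $v$ on its path from $o$. So $C_o$ is a function of the indicators $\one\{\Pi_v=\emptyset\}$. At a boundary edge $(u,v)$, the patches covering $v$ are exactly those of $\Pi_v$, and the intensity of $\Pi_v$ is $\eps w$ restricted to $\{v\in D,\ u\notin D\}$. Given all the indicators, the chosen patches are thus independent samples from these intensities, normalized. The claim follows from~\eqref{e.edge}.

\smallskip\noindent\emph{The conditioning.} Call a boundary edge $(u,v)$ of $C$ \emph{isolated} if no other boundary edge $(u',v')$ of $C$ has $\dist(u,u')\le2\ell$. Each component $C$ gets its own labelling $U^C$ of the whole tree. For each isolated boundary edge $(u,v)$, independently, sample $U^C|_{B_\ell(u)}$ from
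$$\text{the conditional law of }U|_{B_\ell(u)}\text{ given }\phi(U)|_{W_{uv}}=a_{uv}.$$
These balls are disjoint. Outside them, let $U^C=U$. Now define
$$\sigma_x:=\phi(U^C)|_{B_r(x)}\quad\text{for }x\in C,\qquad\qquad Z_x:=\sigma_x(x)\quad\text{for all }x\in V.$$
The root played no role in these definitions, so $Z$ is a FIID.

By the claim, given $C_o$, the labelling $U^{C_o}$ is exactly IID uniform. Hence $\sigma_o$ has law $\pi^X$ given that $o$ is uncovered. Given that $o$ is covered, it has law $(1-\theta)\pi^X+\theta\pi^Y$, by~\eqref{e.vertex}. Altogether,
\begin{equation}\label{e.law}
\sigma_o\text{ has law }(1-t)\pi^X+t\,\pi^Y.
\end{equation}

\smallskip\noindent\emph{The errors.} Call an edge $uv$ \emph{bad} if $\sigma_u$ and $\sigma_v$ differ on $W_{uv}$. An edge with two uncovered endpoints is never bad. An edge with two covered endpoints can be bad only if two different patches meet it, which has probability at most $2\eps^2$.

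Suppose that $u$ is uncovered and $v$ is covered, and let $C$ be the component of $u$. If $(u,v)$ is not isolated, then some patch covers $v$ and another one meets $B_{2\ell+1}(u)$. They are different because a patch is connected and avoids $C$. This has probability at most $b_{2\ell+1}\eps^2$.

If $(u,v)$ is isolated, then, given $C$, the pair $\big(a_{uv},U^C|_{B_\ell(u)}\big)$ has the law of $\big(X|_{W_{uv}},U|_{B_\ell(u)}\big)$. The pattern $X^R|_{W_{uv}}$ is a function of the labels in $B_\ell(u)$. Evaluated at $U^C$, it therefore differs from $a_{uv}$ with conditional probability at most $b_r\eta$. Since $U^C$ is IID, it also differs from $\phi(U^C)|_{W_{uv}}$ with conditional probability at most $b_r\eta$. As $v$ is covered with probability at most $\eps$, this case contributes at most $2b_r\eta\,\eps$.

Counting both orientations, an edge is bad with probability at most
$$4b_r\,\eta\,\eps+3b_{2\ell+1}\,\eps^2.$$
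If no edge inside $B_r(o)$ is bad, then $Z|_{B_r(o)}=\sigma_o$. Indeed, any $x\in B_r(o)$ lies in the window of every edge on the path from $o$ to $x$, so $\sigma_o(x)=\sigma_x(x)$. A union bound over these edges, together with~\eqref{e.law} and $\eps\le4d\kappa t$, gives~\eqref{e.move}. The last statement follows by letting $t\to0$ and then $R\to\infty$. \qed
\medskip

For the rest of the paper, $\tau$ is the law of $T\sim\PGW(\lambda)$, and the letters $s,t$ denote rooted trees. We write $[t]_R$ for the ball of radius $R$ around the root. We write $t+s$ for the tree obtained by attaching the root of $s$ to the root of $t$ as a new child. The subtrees of the children of $o$ form a Poisson process with intensity $\lambda\tau$, so the Mecke formula gives
\begin{equation}\label{e.Mecke}
\E\sum_{u\sim o}F(T_{u\to o},T_{o\to u})=\lambda\iint F(s,t)\,d\tau(s)\,d\tau(t)\qquad\text{for }F\ge0.
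\end{equation}
In particular, the law of $t+s$ is absolutely continuous with respect to $\tau$. For a function $g$ of rooted trees, put $S_g(T):=\sum_{u\sim o}g(T_{u\to o})$.

\proofof{Proposition~\ref{p.endo}} Let $X$ be the indicator of an optimal FIID independent set, with density $\alpha$ and factor map $\phi$. By discarding conflicting vertices, we may assume that $\phi$ produces an independent set on every labelled tree. For measurable $z$ with values in $[0,1]$, define
$$y(t):=\P(X_o=1\mid T=t),\qquad p(s):=\int y(s+t)\,d\tau(t),\qquad Mz(s):=\int z(t+s)\,d\tau(t).$$
Since adjacent vertices are never both chosen,
\begin{equation}\label{e.indep}
y(s+t)+y(t+s)\le1,\qquad\text{and hence}\qquad p+My\le1.
\end{equation}
We first prove that every such $z$ satisfies
\begin{equation}\label{e.plant}
\E z(T)-\lambda\int(Mz+p-1)^+\,d\tau\le\alpha.
\end{equation}

Let $z_R(T):=\E\big(z(T)\mid[T]_R\big)$. Let $X^R$ be the block approximation of $X$, which now depends on the labelled ball of radius $R$. Define $p_R$ from $X^R$ as $p$ was defined from $X$. Then $Mz_R(s)$ and $p_R(s)$ depend only on $[s]_R$. By~\eqref{e.Mecke} and dominated convergence, they tend to $Mz$ and $p$ in $L^1(\tau)$. Put $\delta_R:=(Mz_R+p_R-1)^+$.

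Remove each vertex independently with probability $\eps$. Give each removed vertex $v$ a bit $Z_v$ with mean $z_R(T,v)$, independently given the tree. For a component $C$ of the remaining vertices, call a boundary edge $(u,v)$ isolated if no other boundary edge $(u',v')$ of $C$ has $\dist(u,u')\le2R$. In this case, for $s=T_{u\to v}$, the tree $[s]_R$ is the $R$-ball of $u$ in $C$. These balls are disjoint for different isolated edges.

We complete $C$ to a labelled tree $T^C$ by attaching a new tree in place of $T_{v\to u}$ at each boundary edge $(u,v)$. At an isolated edge, we use the following rule, which depends only on $[s]_R$ and $Z_v$.
\begin{itemize}
\item Take the coupling of two bits with means $Mz_R(s)$ and $p_R(s)$ in which both equal $1$ with probability $\delta_R(s)$. Sample the second bit $J_{uv}$, given that the first one is $Z_v$.
\item Sample a new $\PGW(\lambda)$ tree, and IID labels on it and on $[s]_R$, conditioned on the event that the resulting value of $X^R_u$ is $J_{uv}$.
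\end{itemize}
All other new trees and labels are sampled without conditioning, and all these samplings use independent randomness. For $x\in C$, let $Z_x$ be the output of $\phi$ at $x$ in $T^C$. Then $Z$ is a FIID.

Condition on $o$ not being removed, and on its component $C$ with its boundary edges. By the branching property, the trees $T_{v\to u}$ behind the boundary edges are independent with law $\tau$. So the bits $Z_v$ at the isolated edges are independent with means $Mz_R(s)$, and the bits $J_{uv}$ are independent with means $p_R(s)$. Averaging over these bits undoes the conditioning: the new trees are independent with law $\tau$, and all labels are IID. Thus $(T^C,C,o)$ has the same law as $(T,C,o)$ with IID labels. In particular,
$$\P(Z_o=1)=(1-\eps)\alpha+\eps\,\E z(T).$$

An edge with two $1$'s must have a removed endpoint. For each such edge, set the non-removed endpoint to $0$, or both endpoints if both are removed. This gives a FIID independent set. Edges with two removed endpoints and non-isolated boundary edges affect $o$ with probability $O_{R,\lambda}(\eps^2)$. At an isolated edge $(o,v)$, a conflict requires either that $Z_v=J_{ov}=1$, or that $X_o\ne X^R_o$ in $T^C$. By~\eqref{e.Mecke} and the equality of laws above, the total loss of density is at most
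$$\eps\lambda\int\delta_R\,d\tau+\eps\,\E\big(\deg(o)\one\{X_o\ne X^R_o\}\big)+O_{R,\lambda}(\eps^2).$$
By optimality, this is at least $\eps(\E z(T)-\alpha)$. Divide by $\eps$, then let $\eps\to0$ and $R\to\infty$, to get~\eqref{e.plant}.

The solution of the cavity equation will be a Lagrange multiplier for~\eqref{e.plant}. For $z,g$ in the weakly compact convex set of $[0,1]$-valued elements of $L^2(\tau)$, let
$$\cL(z,g):=\E z(T)+\lambda\int g\,(1-p-Mz)\,d\tau=\E\big[z(T)(1-S_g(T))\big]+\lambda\int g\,(1-p)\,d\tau,$$
where the equality is~\eqref{e.Mecke}. This function is affine and weakly continuous in each variable, and $\min_g\cL(z,g)$ is the left side of~\eqref{e.plant}. By the minimax theorem \cite{Si}, there is a $g$ with $\max_z\cL(z,g)\le\alpha$. On the other hand, $\cL(y,g)\ge\alpha$ by~\eqref{e.indep}. So $y$ maximizes $\cL(\cdot,g)$, and $\cL(y,g)=\alpha$. These two facts say that, almost everywhere,
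\begin{gather}
y=1\ \text{ on }\{S_g<1\},\qquad y=0\ \text{ on }\{S_g>1\},\label{e.cs1}\\
y(s+t)+y(t+s)=1\quad\text{whenever }g(s)>0.\label{e.cs2}
\end{gather}

Put $h:=1-S_g$, so that $S_g(t+s)=1-h(t)+g(s)$. Suppose that $\{g<c<h\}$ has positive measure for some rational $c$. For almost every pair $s,t$ from this set, \eqref{e.cs1} gives $y(t+s)=y(s+t)=1$, contradicting~\eqref{e.indep}. Hence $g\ge h^+$ almost everywhere.

Suppose next that $\{h^+<c<g\}$ has positive measure. For almost every pair $s,t$ from this set, \eqref{e.cs1} gives $y(t+s)=y(s+t)=0$, while $g(s)>0$. This contradicts~\eqref{e.cs2}. Thus $g=h^+$ almost everywhere, which is~\eqref{e.cavity}. \qed

\section{Using two copies of the cavity recursion}\label{s.rep}

As in the bivariate uniqueness criterion of \cite{AB}, we will compare two copies of the tree that share their first generations.

\proofof{Proposition~\ref{p.noendo}} Assume that $g$ is an endogenous solution and $\lambda>e$. Write $G=g(T)$ and $S=S_g(T)$, so that $G=(1-S)^+$, and let $G'$ be an independent copy of $G$. We first show that
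\begin{equation}\label{e.rho}
\rho:=\lambda^2\,\E\min(G,G')>1.
\end{equation}
Put $\mu=\lambda\P(G>0)$, $m=\lambda\E G$ and $\beta=\lambda\P(G=1)$. Since $G=1$ if and only if $S=0$, we have $\beta=\lambda e^{-\mu}$. By~\eqref{e.Mecke},
$$\mu-m=\lambda\,\E\big(S\,\one\{S<1\}\big)=\lambda^2\,\E\big(G'\one\{S+G'<1\}\big)=\lambda^2\,\E\big(G'\one\{G'<G\}\big).$$
Hence $\rho\ge2(\mu-m)+\beta^2$. Also, $\rho\ge\lambda^2\E(GG')=m^2$. If $\rho\le1$, these bounds and $\log x\le x-1$ give
$$\log\lambda=\mu+\log\beta\le m+\frac{1-\beta^2+\log\beta^2}{2}\le1.$$
This contradiction proves~\eqref{e.rho}. We will now use it to show that the variance of $G$ is infinite, which is absurd.

Let $\cG_n$ be the $\sigma$-field generated by the first $n$ generations, with the children of each vertex ordered. Given $\cG_n$, the values $G_x$ of $g$ on the subtrees of the vertices $x$ of generation $n$ are independent copies of $G$. They determine $G$ through~\eqref{e.cavity}. Let
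$$\iota_x:=\big|\E(G\mid\cG_n,G_x=1)-\E(G\mid\cG_n,G_x=0)\big|.$$
We have $\P(G=1)=e^{-\mu}>0$, and $G=0$ whenever some child has value $1$. So $c_0:=\P(G=0)\P(G=1)$ is positive. Given $\cG_n$, the centred projections of $G$ onto the single variables $G_x$ are orthogonal, and the one for $x$ has variance at least $c_0\iota_x^2$. Therefore
\begin{equation}\label{e.var}
\mathrm{Var}(G)\ge c_0\,\E\sum_{x}\iota_x^2.
\end{equation}

Fix $x$, and let $x=x_0,x_1,\dots,x_n=o$ be its path to the root. Let $t_k$ be the subtree of $x_k$ with the subtree of $x_{k-1}$ deleted, and put $\gamma_k:=(1-S_g(t_k))^+$. Then $G$ is obtained from $G_x$ by applying the maps $a\mapsto(\gamma_k-a)^+$ for $k=1,\dots,n$. Their composition is piecewise linear, with slope $(-1)^n$ where no truncation occurs and slope $0$ elsewhere. Its values at $1$ and $0$ thus differ by $(-1)^nL(\gamma_1,\dots,\gamma_n)$, where
$$L(\gamma_1,\dots,\gamma_n):=\mathrm{Leb}\big\{a_0\in(0,1):\ a_k:=\gamma_k-a_{k-1}>0\text{ for }k=1,\dots,n\big\}.$$
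So $\iota_x=\E(L\mid\cG_n)$. The $\sigma$-field $\cG_n$ reveals exactly $[t_k]_k$ from each $t_k$. Iterating~\eqref{e.Mecke} gives
\begin{equation}\label{e.spine}
\E\sum_x\iota_x^2=\lambda^n\,\E\Big[\E\big(L(\gamma_1,\dots,\gamma_n)\,\big|\,[t_1]_1,\dots,[t_n]_n\big)^2\Big],
\end{equation}
where now the $t_k$ are independent with law $\tau$, and so $\gamma_k=g(t_k)$ almost surely.

Fix $j<n$. Let $G^{(j)}$ be the value of $g$ on a tree obtained from $T$ by keeping $[T]_j$ and resampling the later generations. On $L^2((0,1)^2)$, with functions extended by zero outside the square, define
$$K_j\psi(a,a'):=\lambda\,\E\,\psi\big(G-a,\ G^{(j)}-a'\big).$$
This operator preserves positivity. It is bounded and self-adjoint, being a multiple of an average of point reflections compressed to the square.

With probability $e^{-\lambda j}$, the trees $t_1,\dots,t_j$ are single vertices. In that case $\gamma_1=\dots=\gamma_j=1$, and so $L(\gamma_1,\dots,\gamma_n)=L(\gamma_{j+1},\dots,\gamma_n)$. Restrict~\eqref{e.spine} to this event, and condition only on $[t_k]_j$ for $k>j$. By Jensen's inequality, this can only decrease the expectation. The second moment of a conditional expectation is the expected product of two conditionally independent copies, and hence
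\begin{equation}\label{e.oper}
\E\sum_x\iota_x^2\ge\lambda^je^{-\lambda j}\,\big\langle\one,K_j^{\,n-j}\one\big\rangle.
\end{equation}

Here is where endogeny is used. Since $G$ is a function of $T$, we have $G^{(j)}\to G$ in $L^2$ as $j\to\infty$. By the continuity of translations, $K_j\psi\to K_\infty\psi$ for every $\psi$, where $K_\infty$ is defined with $G$ in place of $G^{(j)}$. For the indicator $\psi$ of the strip $\{|a-a'|<\delta\}$ in the square,
$$K_\infty\psi(a,a')=\lambda\,\P\big(G>\max(a,a')\big)\,\psi(a,a').$$
Therefore, as $\delta\to0$,
$$\frac{\|K_\infty\psi\|_2^2}{\|\psi\|_2^2}=\frac{\int_0^1\min(a,\delta)\,\lambda^2\,\P(G>a)^2\,da}{\int_0^1\min(a,\delta)\,da}\longrightarrow\lambda^2\int_0^1\P(G>a)^2\,da=\rho.$$
By~\eqref{e.rho}, we can fix $\delta$ and then $j$ so that $\|K_j\psi\|_2^2\ge\rho'\|\psi\|_2^2$ for some $\rho'>1$. Positivity, and Jensen's inequality for the spectral measure of $\psi$, give
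$$\big\langle\one,K_j^{2k}\one\big\rangle\ge\big\langle\psi,K_j^{2k}\psi\big\rangle\ge(\rho')^k\,\|\psi\|_2^2.$$
Taking $n=j+2k$ and $k\to\infty$ in~\eqref{e.var} and~\eqref{e.oper} gives $\mathrm{Var}(G)=\infty$, as promised. \qed

\begin{thebibliography}{CGHV15}

\bibitem[AB05]{AB} D. Aldous and A. Bandyopadhyay. A survey of max-type recursive distributional equations. {\it Ann. Appl. Probab.} 15, 2005.

\bibitem[AL07]{AL} D. Aldous and R. Lyons. Processes on unimodular random networks. {\it Electron. J. Probab.} 12, 2007.

\bibitem[BSV15]{BSV} \'A. Backhausz, B. Szegedy and B. Vir\'ag. Ramanujan graphings and correlation decay in local algorithms. {\it Random Structures Algorithms} 47, 2015.

\bibitem[BV17]{BV} \'A. Backhausz and B. Vir\'ag. Spectral measures of factor of i.i.d.\ processes on vertex-transitive graphs. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017.

\bibitem[BGT13]{BGT} M. Bayati, D. Gamarnik and P. Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. {\it Ann. Probab.} 41, 2013.

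\bibitem[Bol81]{Bol} B. Bollob\'as. The independence ratio of regular graphs. {\it Proc. Amer. Math. Soc.} 83, 1981.

\bibitem[BLS11]{BLS} C. Bordenave, M. Lelarge and J. Salez. The rank of diluted random graphs. {\it Ann. Probab.} 39, 2011.

\bibitem[Bow10]{Bow} L. Bowen. Non-abelian free group actions: Markov processes, the Abramov--Rohlin formula and Yuzvinskii's formula. {\it Ergodic Theory Dynam. Systems} 30, 2010.

\bibitem[CK13]{CK} C. T. Conley and A. S. Kechris. Measurable chromatic and independence numbers for ergodic graphs and group actions. {\it Groups Geom. Dyn.} 7, 2013.

\bibitem[CKT13]{CKT} C. T. Conley, A. S. Kechris and R. D. Tucker-Drob. Ultraproducts of measure preserving actions and graph combinatorics. {\it Ergodic Theory Dynam. Systems} 33, 2013.

\bibitem[Cs16]{Cs} E. Cs\'oka. Independent sets and cuts in large-girth regular graphs. arXiv:1602.02747.

\bibitem[CGHV15]{CGHV} E. Cs\'oka, B. Gerencs\'er, V. Harangi and B. Vir\'ag. Invariant Gaussian processes and independent sets on regular graphs of large girth. {\it Random Structures Algorithms} 47, 2015.

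\bibitem[GNS06]{GNS} D. Gamarnik, T. Nowicki and G. Swirszcz. Maximum weight independent sets and matchings in sparse random graphs. Exact results using the local weak convergence method. {\it Random Structures Algorithms} 28, 2006.

\bibitem[GS17]{GS} D. Gamarnik and M. Sudan. Limits of local algorithms over sparse random graphs. {\it Ann. Probab.} 45, 2017.

\bibitem[HV15]{HV} V. Harangi and B. Vir\'ag. Independence ratio and random eigenvectors in transitive graphs. {\it Ann. Probab.} 43, 2015.

\bibitem[HW18]{HW} C. Hoppen and N. Wormald. Local algorithms, regular graphs of large girth, and random regular graphs. {\it Combinatorica} 38, 2018.

\bibitem[Ind26]{Ind} The independence ratio of random regular graphs and the limits of factors of iid. Preprint, arXiv:2612.51040.

\bibitem[KS81]{KS} R. M. Karp and M. Sipser. Maximum matchings in sparse random graphs. {\it Proc. 22nd FOCS}, 1981.

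\bibitem[Ly17]{Ly} R. Lyons. Factors of IID on trees. {\it Combin. Probab. Comput.} 26, 2017.

\bibitem[LN11]{LN} R. Lyons and F. Nazarov. Perfect matchings as IID factors on non-amenable groups. {\it European J. Combin.} 32, 2011.

\bibitem[PR25]{PR} G. Pete and S. Rokob. Nonamenable Poisson zoo. Preprint, 2025.

\bibitem[RV17]{RV} M. Rahman and B. Vir\'ag. Local algorithms for independent sets are half-optimal. {\it Ann. Probab.} 45, 2017.

\bibitem[Si58]{Si} M. Sion. On general minimax theorems. {\it Pacific J. Math.} 8, 1958.

\bibitem[WH01]{WH} M. Weigt and A. K. Hartmann. Minimal vertex covers on finite-connectivity random graphs: a hard-sphere lattice-gas picture. {\it Phys. Rev. E} 63, 2001.

\end{thebibliography}

\end{document}
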